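\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\sJ}{{\mathsf J}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Transport Exponents of Sturmian Hamiltonians]{Almost Sure Frequency Independence and Phase Dependence of the Transport Exponents of Sturmian Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider wave packet spreading for Schr\"odinger operators with Sturmian potentials. For every coupling and every $p>0$, we show that the $p$-th moment of the position, with no time average, grows like $t^{p\beta(p)+o(1)}$, where $\beta(p)\in(0,1)$ is the same for Lebesgue almost every frequency and phase. The phase-averaged moment also has an almost sure exponent, and that exponent is strictly larger. For almost every frequency, each transport exponent of finite order depends on the phase, while the exponent of the wave front does not. This answers a question of Damanik and Gorodetski.
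\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

This paper concerns the time evolution generated by the Sturmian Hamiltonians
$$
[Hu](n)=u(n+1)+u(n-1)+\lambda\chi_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\,u(n)
$$
on $\ell^2(\Z)$, with coupling $\lambda>0$, irrational frequency $\alpha\in(0,1)$ and phase $\omega\in[0,1)$. They are the standard models of a one-dimensional quasicrystal. The spectrum $\Sigma$ does not depend on $\omega$ and has measure zero \cite{BIST}. We write $\cN$ for the density of states measure and also for its distribution function.

The spreading of a wave packet is measured by the moments
$$
\cM_p(t)=\sum_{n\in\Z}|n|^p\,|\langle\delta_n,e^{-itH}\delta_0\rangle|^2,\qquad p>0.
$$
The transport exponents $\beta^+(p)$ and $\beta^-(p)$ are the upper and lower limits of $\log \cM_p(t)/(p\log t)$ as $t\to\infty$. Replacing $\cM_p(t)$ by $\frac2t\int_0^\infty e^{-2t'/t}\cM_p(t')\,dt'$ gives the time-averaged exponents $\tilde\beta^\pm(p)$. All four are nondecreasing in $p$. Their limits are denoted by $\alpha_l^\pm,\tilde\alpha_l^\pm$ as $p\to0$ and by $\alpha_u^\pm,\tilde\alpha_u^\pm$ as $p\to\infty$.

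Damanik and Gorodetski proved that for $\lambda\ge24$ the dimension of $\Sigma$ is almost everywhere constant in $\alpha$, and they raised the corresponding problem for the dynamics \cite[Question~6.6]{DG}.

\begin{question}\label{q.main}
Fix $\lambda>0$. Which transport exponents take a single value for Lebesgue almost every frequency? Are they independent of the phase, or must one average over it?
\end{question}

Several partial results are available. The time-averaged exponents are positive when the partial quotients of $\alpha$ have bounded averages \cite{DKL}, a condition that fails for almost every $\alpha$. For the Fibonacci frequency, Damanik and Tcheremchantsev proved sub-ballistic upper bounds at large coupling \cite{DT07}, and Damanik, Gorodetski and Yessen identified $\tilde\alpha_u^\pm$ at all couplings and found it to be independent of $\omega$ \cite{DGY}. For almost every frequency, Damanik, Gorodetski, Liu and Qu obtained an upper bound in the large coupling regime \cite{DGLQ}. Cao and Qu \cite{CQ} answered the questions of \cite{DG} on the dimensions of $\Sigma$ and $\cN$ for $\lambda\ge24$. In the physics literature, Pi\'echon \cite{P} predicted from a perturbative analysis of the Fibonacci chain that the exponent of order $p$ equals the generalized dimension $D_{1-p}$ of $\cN$. For Jacobi matrices with self-similar spectra, relations of this kind were found and studied in \cite{M,GS,BS}.

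We answer Question~\ref{q.main} at all couplings.

\begin{theorem}\label{t.main}
For every $\lambda>0$ there are $c>0$ and continuous functions $\beta,\bar\beta$ on $(0,\infty)$ with
$$
c\le\beta(p)<\bar\beta(p)\le1-c\qquad\text{for all }p>0,
$$
such that the following holds for Lebesgue almost every $\alpha$.
\begin{itemize}
\item[(a)] For almost every $\omega$ and all $p>0$, we have $\cM_p(t)=t^{p\beta(p)+o(1)}$. Hence $\beta^\pm(p)=\tilde\beta^\pm(p)=\beta(p)$.
\item[(b)] For all $p>0$, both $\int_0^1\cM_p(t)\,d\omega$ and $\int\cN([E-\frac1t,E+\frac1t])^{-p}\,d\cN(E)$ are equal to $t^{p\bar\beta(p)+o(1)}$.
\item[(c)] For a residual set of $\omega$ and all $p>0$, the exponents $\beta^-(p),\tilde\beta^-(p)$ are at most $\beta(p)$, and the exponents $\beta^+(p),\tilde\beta^+(p)$ are at least $\bar\beta(p)$.
\item[(d)] For every $\omega$, we have $\alpha_u^\pm=\tilde\alpha_u^\pm=\lim_{p\to\infty}\bar\beta(p)$.
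\end{itemize}
\end{theorem}

Thus all the transport exponents are almost surely constant, and transport is anomalous however weak the coupling. Fixing a typical phase and averaging the moment over the phase lead to different constants. Part (b) says that $\bar\beta(p)=D_{1-p}$, so Pi\'echon's formula is correct for the averaged moment and fails, for every $p$, for almost every individual operator. By (c), the exponent $\tilde\beta^+(p)$ depends on the phase, and for a generic phase the moment has no single growth rate. Dependence on the initial site is familiar from renormalization heuristics \cite{AH}, but we know of no earlier proof. Finally, (a) and (d) show that $\beta(p)$ never reaches its limit as $p\to\infty$. In particular it is not constant, which is the property called quantum intermittency.

The proof has three main ingredients. The first is a bounded covariation principle for Floquet solutions. It plays the role that the principle of Liu, Qu and Wen \cite{LQW} for band lengths at $\lambda\ge24$ plays in \cite{DG}, and it follows for all $\lambda$ from a Lax equation. As in \cite{CQ}, Kingman's theorem then produces a pressure function. The second is a lower bound on transport at each individual time, obtained by pairing the wave packet with the energy derivative of a solution. The third is an explicit computation for long strings of large partial quotients, which exhibits sites where transport is slower than average.

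Section~\ref{s.pressure} introduces the pressure functions and states a stronger form of Theorem~\ref{t.main}. Section~\ref{s.bands} contains the estimates for traces and solutions. Sections~\ref{s.cov}, \ref{s.transport} and \ref{s.slow} treat the three ingredients in turn, and Section~\ref{s.proof} combines them. Open problems are listed in Section~\ref{s.open}.

\section{Two Pressure Functions and Almost Everywhere Constancy with Respect to Ergodic Measures}\label{s.pressure}

Fix $\lambda>0$. Unless stated otherwise, $C,c>0$ and the constants implicit in $\asymp$ depend only on $\lambda$ and, where it occurs, on the parameter $s$.

Let $\alpha=[a_1,a_2,\ldots]$ have convergents $p_k/q_k$, with $q_0=1$, and let $G\alpha=[a_2,a_3,\ldots]$ be the Gauss map. Let $\Omega_\alpha\subset\{\mathtt0,\mathtt1\}^\Z$ be the closure of the set of sequences $v_n=\chi_{[1-\alpha,1)}(n\alpha+\omega\bmod1)$. Its unique shift-invariant probability measure $m_\alpha$ is the image of $d\omega$. From now on $H$ has potential $\lambda v$ with $v\in\Omega_\alpha$, and $\mu_v$ is the spectral measure of $\delta_0$.

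In the free group on $\mathtt0,\mathtt1$ put
$$
W_{-1}=\mathtt0^{-1}\mathtt1,\qquad W_0=\mathtt0,\qquad W_{k+1}=W_k^{a_{k+1}}W_{k-1}.
$$
For $k\ge0$ the words $W_k$ and $W_kW_{k-1}$ are called \emph{$k$-blocks}. Their lengths lie in $[q_k,2q_k]$, and $|W_k|=q_k$. We recall some standard facts; compare \cite{DL,AF}. Every $v\in\Omega_\alpha$ has a unique partition into $k$-blocks, and these partitions are nested. Let $\Lambda_k(v)$ be the block containing the origin. Replacing the two blocks by $\mathtt0$ and $\mathtt1$, with $\Lambda_k(v)$ at index zero, gives a sequence $v^{(k)}\in\Omega_{G^k\alpha}$. The same replacement turns $W_{j+k}$ into the word $W_j$ of $G^k\alpha$. Under $m_\alpha$, the law of $v^{(k)}$ is $m_{G^k\alpha}$ weighted by the length of $\Lambda_k$, and given $v^{(k)}$ the origin is uniformly distributed in $\Lambda_k$.

For $n\ge2$, both $n$-blocks are prefixes of $W_nW_n$. Let $r_n(v)\in\Z/q_n\Z$ be the position of the origin in $\Lambda_n(v)$, the first site having position $1$. Each value of $r_n$ has probability between $1/(2q_n)$ and $2/q_n$, and for $F,\Phi\ge0$,
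\begin{equation}\label{e.indep}
\int F(r_n(v))\,\Phi(v^{(n)})\,dm_\alpha\le\frac2{q_n}\sum_rF(r)\int\Phi\,dm_{G^n\alpha}.
\end{equation}

Let $\rho_E$ be the homomorphism into $SL(2,\R)$ given on the letters by
$$
\rho_E(b)=\begin{pmatrix}E-\lambda b&1\\-1&0\end{pmatrix}.
$$
Solutions of $Hu=Eu$ satisfy $(u(l+1),u(l))=(u(l),u(l-1))\rho_E(v_l)$. Put $M_n=\rho_E(W_n)$, $x_n=\tr M_n$ and $\sigma_n=\{E:|x_n|\le2\}$. The set $\sigma_n\subset[-2,2+\lambda]$ consists of $q_n$ \emph{bands}, each mapped monotonically onto $[-2,2]$ by $x_n$. The part of a band where $|x_n|\le1$ is its \emph{core}. Let $\cE_n$ be the set of zeros of $x_n$.

Place $W_n$ on the sites $1,\dots,q_n$ and extend it periodically. If $|x_n(E)|<2$, let $\psi_E$ be a Floquet solution with $|\mathrm{Im}\,\psi_E(1)\overline{\psi_E(0)}|=1$, and set
$$
\Psi_E(r)=(\psi_E(r),\psi_E(r-1)),\qquad T_n(E)=\sum_{r=1}^{q_n}|\psi_E(r)|^2,\qquad g_E(r)=\frac{|\psi_E(r)|^2}{T_n(E)}.
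$$
The level $n$ will be clear from the context. The Floquet solutions with a given multiplier form an orthogonal basis of $\mathbb C^{q_n}$, and $|\psi_E(r)\psi_E(r-1)|\ge1$. Hence, for $|y|<2$,
\begin{equation}\label{e.weights}
\sum_{E:\,x_n(E)=y}g_E(r)=1,\qquad T_n(E)\ge q_n,\qquad g_E(r)\ge T_n(E)^{-2}.
\end{equation}
For $s>0$ define the partition functions
\begin{gather*}
Y_n(r)=\sum_{E\in\cE_n}g_E(r)\,T_n(E)^{-s},\qquad Z_n(r)=Y_n(r)+Y_n(r-1),\\
\bar Z_n=\frac1{q_n}\sum_rZ_n(r)=\frac2{q_n}\sum_{E\in\cE_n}T_n(E)^{-s}.
\end{gather*}
Note that $Z_n(r)\le2$ and $Z_n(r+1)\asymp Z_n(r)$. We write $Y_n(v)$ and $Z_n(v)$ for the values at $r=r_n(v)$.

\begin{defi}
A level $k$ is \emph{good} if $k\ge6$ and $a_{k-3}=\dots=a_{k+3}=3$. An increasing sequence $(n_i)$ of good levels is \emph{dense} if $\log q_{n_{i+1}}/\log q_{n_i}\to1$.
\end{defi}

\begin{theorem}\label{t.pressure}
Let $\nu$ be a $G$-invariant ergodic probability measure of full support with $\int\log a_1\,d\nu<\infty$. There are convex functions $P,\bar P$ and constants $C,c>0$, depending on $\lambda$ and $\nu$, such that
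$$
-Cs\le P(s)<\bar P(s)\le-(1+c)s\qquad\text{for all }s>0,
$$
and $\nu$-almost every $\alpha$ has a dense sequence of levels $n$ along which
$$
\frac{\log Y_n(v)}{\log q_n}\to P(s),\qquad \frac{\log\bar Z_n}{\log q_n}\to\bar P(s)
$$
for $m_\alpha$-almost every $v$ and all $s>0$.
\end{theorem}

In particular, $P$ and $\bar P$ are decreasing homeomorphisms of $(0,\infty)$ onto $(-\infty,0)$. They determine the exponents through Bowen-type equations.

\begin{theorem}\label{t.main2}
For $\nu$ as above, the conclusions of Theorem~\ref{t.main} hold for $\nu$-almost every $\alpha$, with $\beta$ and $\bar\beta$ defined by
$$
P(p\beta(p))=-p,\qquad\bar P(p\bar\beta(p))=-p.
$$
\end{theorem}

\section{Traces, Solution Norms, and Bands}\label{s.bands}

\subsection*{Traces}
Let $S$ be the set of $GL(2,\R)$-conjugacy classes of homomorphisms $\rho$ from the free group into $SL(2,\R)$ for which the commutator of the generators has trace $2+\lambda^2$. It contains every $\rho_E$, and we use the notation $M_n,x_n$ on all of $S$. For $\rho_E$, the matrix $M_{-1}$ is independent of $E$ and $x_{-1}=2$.

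The following facts are classical; see \cite{G03}. For any basis $(w,w')$ of the free group, the commutator of $\rho(w)$ and $\rho(w')$ has trace $2+\lambda^2$, so these matrices have no common eigenvector. The traces $x,y,z$ of $\rho(w),\rho(w'),\rho(ww')$ identify $S$ with the smooth surface
\begin{equation}\label{e.cubic}
x^2+y^2+z^2-xyz=4+\lambda^2.
\end{equation}
If two of these traces are bounded, then so is the third, and $\rho(w),\rho(w')$ are bounded in a suitable \emph{frame}. By a frame we mean a Euclidean norm on $\R^2$ of determinant one.

The first lemma is a form of Bowditch's connectedness argument \cite{Bo}.

\begin{lemma}\label{l.farey}
Suppose that $n\ge1$ and $|x_{-1}|,|x_n|\le2$ at a point of $S$. Then $\min(|x_{j-1}|,|x_j|)<2$ for $1\le j<n$, and $|x_j|\le C$ for $j\le n$.
\end{lemma}

\begin{proof}
Primitive elements, up to conjugacy and inversion, are the vertices of the Farey tessellation, and bases are its edges. The word $W_j$ sits at $p_j/q_j$, and $W_{-1}$ at $\infty$. If an edge carries the traces $x,y$, then the two opposite vertices carry the roots $z,z'$ of \eqref{e.cubic}, with $z+z'=xy$ and $(z-z')^2=(x^2-4)(y^2-4)+4\lambda^2$.

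Suppose $|x|,|y|\ge2$. The roots are then distinct, so one of them satisfies $|z|>|xy|/2\ge\max(|x|,|y|)$. The next vertex beyond the edge $(x,z)$ satisfies $|xz-y|>|xz|/2$, and similarly for $(y,z)$. By induction, all traces strictly on that side of the edge exceed $2$ in modulus. Thus an edge separating $W_{-1}$ from $W_n$ has an endpoint with trace in $(-2,2)$. This gives the first claim.

Now let $0\le j<n$ and $|x_j|>2$. Each of the edges $(W_j,W_{j-1})$ and $(W_j,W_jW_{j-1})$ either separates $W_{-1}$ from $W_n$ or ends at one of them. Their second endpoints therefore have traces in $[-2,2]$, and \eqref{e.cubic} bounds $x_j$.
\end{proof}

Since $\Sigma\subset\sigma_{k-1}\cup\sigma_k$ for all $k\ge1$ \cite{BIST}, all $x_j$ are bounded by $C$ on $\Sigma$. The next argument goes back to \cite{IRT}. Put $d_j=a_{j+1}$ if $|x_j|\le2$, and $d_j=C^{a_{j+1}}$ otherwise.

\begin{lemma}\label{l.growth}
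Let $E\in\Sigma\cup\sigma_n$ and $0\le k\le n$, and let $w$ be a prefix of an $n$-block that consists of whole $k$-blocks. Then $\rho_E(w)$ is a linear combination of $I,M_{k-1},M_k,M_kM_{k-1}$ with coefficients bounded by $\prod_{j=k}^{n-1}(Cd_j)^2$.
\end{lemma}

\begin{proof}
For $j\le n$, the matrices $I,M_{j-1},M_j,M_jM_{j-1}$ form a basis of the matrix algebra. Its multiplication table is polynomial in three traces, hence bounded. Let $\|\cdot\|_j$ be the $\ell^1$ norm of the coordinates. The Cayley--Hamilton theorem gives $\|M_j^i\|_j\le Cd_j$ for $0\le i\le a_{j+1}$, and therefore $\|\cdot\|_j\le Cd_j\|\cdot\|_{j+1}$. A prefix made of $j$-blocks is a prefix made of $(j+1)$-blocks followed by $W_j^i$ or $W_j^iW_{j-1}$ with $i\le a_{j+1}$. Now use downward induction on $j$.
\end{proof}

\subsection*{Rotation numbers}
Let $\cN_n$ be the integrated density of states for the periodic word $W_n$, and put $\cN_\infty=\cN=\lim\cN_n$. The function $q_n\cN_n$ is an integer where $|x_n|\ge2$, and it equals $i-\frac12$ at the $i$-th zero of $x_n$. Lift the actions of $\rho_E(\mathtt0)$ and $\rho_E(\mathtt1)$ on the projective line $\R/\pi\Z$ to $\R$, continuously in $E$. By oscillation theory, we can choose the orientation and the lifts so that they are nondecreasing in $E$ and the lift of $M_n$ has rotation number $\pi q_n\cN_n(E)$.

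\begin{lemma}\label{l.rot}
{\rm(a)} For $0\le j<n\le\infty$ we have $|\cN_n-\cN_j|\le C_0/q_{j+1}$, with an absolute constant $C_0$.

{\rm(b)} Let $0\le j<n$ and $a_{j+1}=3$, and let $q'$ be the number of $(j+1)$-blocks in $W_n$. The core of each band of $x_j$ contains at least $q'$ zeros of $x_n$ and has $\cN$-measure at least $1/(2q_{j+1})$.
\end{lemma}

\begin{proof}
(a) The rotation number is homogeneous, and additive up to a bounded error. Thus $q_{j+1}\cN_{j+1}=a_{j+1}q_j\cN_j+q_{j-1}\cN_{j-1}+O(1)$. The numbers $e_j=q_jq_{j+1}(\cN_{j+1}-\cN_j)$ satisfy $e_0=O(1)$ and $e_j=-e_{j-1}+O(q_j)$. Hence $e_j=O(q_j)$, and we sum over $j$.

(b) At the two endpoints of the core, $M_j^3=\pm I$, and its lifts are translations that differ by $\pi$. The matrix $M_n$ is a product of $q'$ factors $M_j^3$ and of other factors whose lifts are nondecreasing in $E$. Its rotation number therefore increases by at least $q'\pi$ across the core. For the last claim, use $q'\ge q_n/(2q_{j+1})$ and let $n\to\infty$.
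\end{proof}

\subsection*{Solution norms}
Let a word $w$ occupy an interval $\Lambda$ with first site $l$. Define the quadratic form $Q_w(\xi)=\|u\|_\Lambda^2=\sum_{m\in\Lambda}u(m)^2$, where $u$ is the solution at the real energy $E$ with $(u(l),u(l-1))=\xi$. Put
$$
\tau(w)=\sqrt{\det Q_w},\qquad\tau_k=\tau(W_k).
$$
This is the quantity used by Killip, Kiselev and Last \cite{KKL}, following \cite{JL}. We have $Q_{ww'}(\xi)=Q_w(\xi)+Q_{w'}(\xi\rho_E(w))$. Minkowski's determinant inequality gives $\tau(ww')\ge\tau(w)+\tau(w')$, and $\tau(w)=1$ if $|w|=2$.

By the Cauchy--Binet formula, $\tau(w)$ bounds the Hilbert--Schmidt norm of the variation of constants operator on $\Lambda$. So if solutions $u_z,u_E$ at the energies $z\in\mathbb C$ and $E$ agree at $m-1$ and $m$ for some $m\in\Lambda$, then
\begin{equation}\label{e.volterra}
\|u_z-u_E\|_\Lambda\le|z-E|\,\tau(w)\,\|u_z\|_\Lambda,\qquad\|\partial_Eu_E\|_\Lambda\le\tau(w)\|u_E\|_\Lambda.
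\end{equation}
In particular $|\partial_E\log\tau|\le2\tau$, that is, $1/\tau$ is $2$-Lipschitz in $E$.

Let $M^\circ$ denote the traceless part of $M$, and let $\sJ=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The product rule gives $\partial_E\rho_E(w)=-Q_w\sJ\rho_E(w)$, so
\begin{equation}\label{e.deriv}
x_n'=-\tr(Q_{W_n}\sJ M_n^\circ).
\end{equation}
The symmetric matrix $\sJ M_n^\circ$ is semidefinite on $\sigma_n$. If $x_n=\pm2\cos\varphi$ with $0<\varphi<\pi$, and $\Psi_E(1)=\xi_1+i\xi_2$, then it equals $\pm\sin\varphi\,(\xi_1^T\xi_1+\xi_2^T\xi_2)$. Since $|\det(\xi_1,\xi_2)|=1$, we obtain
\begin{equation}\label{e.floquet}
T_n=2|\varphi'|\ge2\tau_n,\qquad\|M_n^\circ\|\asymp\sin\varphi\,|\Psi_E(1)|^2\quad\text{in every frame}.
\end{equation}

\subsection*{Good levels}
For good $k$, let $\cB_k$ be the family of all bands of $x_{k-2}$, $x_{k-1}$ and $x_k$. Each of them contains a zero of $x_k$, by Lemma~\ref{l.rot}(b).

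\begin{lemma}\label{l.frame}
Let $k$ be good and $E\in B\in\cB_k$. There is a frame $|\cdot|_*$ such that $\|\rho_E(w)\|_*\le C$ for all $j$-blocks $w$ with $k-4\le j\le k+2$, and $Q_w\asymp\tau_k|\cdot|_*^2$ if also $j\ge k-2$.
\end{lemma}

\begin{proof}
Let $i=k-4$. By Lemma~\ref{l.farey}, the matrices $U,V$ of the two $i$-blocks are bounded in some frame. The blocks in the statement consist of boundedly many $i$-blocks, so their matrices are bounded too. Let $L=\|Q_{W_i}\|_*$. Since $W_{i-1}$ is a prefix of $W_i$, we have $Q_w\le CL|\cdot|_*^2$.

If $j\ge i+2$, then $w$ contains consecutive $i$-blocks of the types $\mathtt{010}$, each beginning with $W_i$. Choose a linear functional $f$ of norm one with $Q_{W_i}\ge Lf^2$. Let $\xi'$ be the data of the solution at the start of the middle block. Then
$$
Q_w(\xi)\ge L\big(f(\xi'U^{-1})^2+f(\xi')^2+f(\xi'V)^2\big)\ge cL|\xi|_*^2
$$
by compactness, because $U$ and $V$ have no common eigenvector. Taking determinants gives $L\asymp\tau_k$.
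\end{proof}

\begin{lemma}\label{l.band}
Let $k$ be good, let $B\in\cB_k$ be a band of $x_j$, and let $E_B\in B\cap\cE_k$. The following holds for all $E\in B$ and $v\in\Omega_\alpha$.
\begin{itemize}
\item[(a)] $|x_j'(E)|\asymp\tau_k(E)\asymp T_k(E_B)\asymp|B|^{-1}$.
\item[(b)] For $l\in\{0,-1\}$, the maximum of $|u(l)|^2/\|u\|^2_{\Lambda_k(v)}$ over solutions of $Hu=Eu$ is comparable to $g_{E_B}(r_k(v)+l)$.
\item[(c)] $\mu_v(B)\le Cg_{E_B}(r_k(v))$. Both $B$ and the interval of radius $c|B|$ about $E$ have $\cN$-measure at most $C/q_k$. For $n\ge k$, the band $B$ contains at most $Cq_n/q_k$ zeros of $x_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|M_j^\circ\|_*\asymp1$, since $M_j$ and $M_{j-1}$ are bounded and their commutator has trace $2+\lambda^2$. So \eqref{e.deriv} and Lemma~\ref{l.frame} give $|x_j'|\asymp\tau_k$ on $B$, whence $\int_B\tau_k\,dE\asymp1$. By \eqref{e.volterra}, $\tau_k$ varies by a bounded factor on $B$, and so does $\|u_E\|_{\Lambda_k(v)}$ when $u_E(0),u_E(-1)$ are held fixed. This proves (a) and reduces (b) to $E=E_B$. At that energy, the vectors $\xi_1,\xi_2$ are bounded in the frame $|\cdot|_*$ by \eqref{e.floquet}, and their determinant is $\pm1$. Thus $u=c_1\mathrm{Re}\,\psi_E+c_2\mathrm{Im}\,\psi_E$ has squared norm comparable to $T_k(|c_1|^2+|c_2|^2)$ on either $k$-block. This gives (b).

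For (c), let $I$ be the interval of radius $c|B|$ about $E$, and let $\Lambda$ be a $k$-block of $v$. Let $\Pi$ be the rank two projection in $\ell^2(\Lambda)$ onto the solutions at energy $E$. By \eqref{e.volterra}, any solution at an energy in $I$ satisfies $\|u\|_\Lambda^2\le2\|\Pi u\|^2$. Inserting this into the eigenfunction expansion of $H$ gives
$$
\sum_{m\in\Lambda}\langle\delta_m,\one_I(H)\delta_m\rangle\le2\tr(\Pi\one_I(H)\Pi)\le4.
$$
Averaging over blocks gives $\cN(I)\le4/q_k$. The same expansion, with (b), gives $\mu_v(I\cap B)\le Cg_{E_B}(r_k(v))$. Applying the inequality for $\|u\|_\Lambda^2$ to the orthonormal basis $\{T_n(E')^{-1/2}\psi_{E'}\}_{E'\in\cE_n}$ (Floquet multiplier $i$), and summing over the $k$-blocks of $W_n$, gives $\#(I\cap\cE_n)\le4q_n/q_k$. Finally, boundedly many such intervals cover $B$.
\end{proof}

\section{Bounded Covariation and Multiplicativity of the Partition Functions}\label{s.cov}

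Fix $n\ge2$. The curve $\Gamma=\{x_n=0\}\subset S$ is a circle, by \eqref{e.cubic}. Write $U=\rho(\mathtt0)$, $V=\rho(\mathtt1)$, and, for the next proposition only, $p=p_n$ and $q=q_n$. As a cyclic word, $W_n$ codes the rotation $i\mapsto i+p\bmod q$ of $\{0,\dots,q-1\}$, the letter $\mathtt1$ being read when $i\ge q-p$. Let $J_i$ be the image under $\rho$ of one period, read from the point $i$. Put
$$
K=(U^{-1}V+VU^{-1})^\circ,\qquad f_i=|\tr(J_iK)|.
$$
The $f_i$ are functions on $\Gamma$, and they are invariant under $(U,V)\mapsto(-U,-V)$.

\begin{prop}\label{p.cov}
Each component of $\Gamma\cap\{|x_{-1}|\le2\}$ is an arc that $x_{-1}$ maps diffeomorphically onto $[-2,2]$. On such an arc each $f_i$ varies by at most a factor $C$. Moreover, $f_i\asymp\|J_i\|$ in any frame in which $U$ and $V$ are bounded by $C$.
\end{prop}

\begin{proof}
We write down a vector field on $\Gamma$; it is an explicit form of Goldman's twist flow \cite{G86}. Let $L_i=\sum_{l<i}J_l$ for $0\le i\le q$. These matrices are traceless. Set
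$$
\dot U=-UL_p,\qquad\dot V=L_{q-p}V.
$$
We have $J_lU=UJ_{l+p}$ for $l<q-p$, and $J_lV=VJ_{l+p-q}$ for $l\ge q-p$. Summing these identities gives
\begin{equation}\label{e.lax}
\begin{aligned}
\dot U&=L_iU-UL_{i+p}&&(0\le i\le q-p),\\
\dot V&=L_iV-VL_{i+p-q}&&(q-p\le i\le q).
\end{aligned}
\end{equation}
Along a period the terms telescope, so $\dot J_i=L_iJ_i-J_iL_i$. Starting from $i=q-p$, we also find that $X=UV$ and $X=VU$ both satisfy $\dot X=L_{q-p}X-XL_p$. Hence $x_n$ and the trace of $UV(VU)^{-1}$ are preserved. The construction commutes with conjugation, so it defines a vector field on $\Gamma$.

By \eqref{e.lax} with $i=q-p$, the derivative of $U^{-1}V$ is $L_qU^{-1}V$. Conjugating $U^{-1}V$ by either $U$ or $V$ yields $VU^{-1}$. Shifting the index by $p$, we therefore get
$$
\dot x_{-1}=\sum_i\tr(J_iU^{-1}V)=\sum_i\tr(J_iVU^{-1})=\tfrac12\sum_i\tr(J_iK).
$$
From $\tr(U^{-1}VUV^{-1})=2+\lambda^2$ one computes $\det K=4+\lambda^2-x_{-1}^2$.

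Consider a point of $\Gamma$ with $|x_{-1}|\le2$. By Lemma~\ref{l.farey}, $U$ and $V$ are bounded in some frame. There $\sJ K$ is a bounded definite matrix with determinant at least $\lambda^2$. The matrices $\sJ J_i$ are definite, and they all have the same sign because the $J_i$ are conjugate in $SL(2,\R)$. So the numbers $\tr(J_iK)$ have a common sign, and $f_i\asymp\|J_i\|$. It follows that $|\dot x_{-1}|\asymp\sum_l\|J_l\|>0$ and
$$
|\dot f_i|\le C\|L_i\|\,\|J_i\|\le Cf_i\,|\dot x_{-1}|.
$$
The resulting inequality $|d\log f_i/dx_{-1}|\le C$ does not involve the frame, and we integrate it.
\end{proof}

\begin{lemma}\label{l.match}
Let $j\ge1$, $a_j=3$ and $n\ge j+2$, and let $B$ be a band of $x_{j-1}$. Let $\cE'$ be the set $\cE_{n-j}$ for the frequency $G^j\alpha$, and let $q'=\#\cE'$. There is a map $E\mapsto E'$ from $\cE_n\cap\mathrm{int}\,B$ to $\cE'$ with the following properties.
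\begin{itemize}
\item[(a)] Any $q'$ consecutive zeros are mapped bijectively onto $\cE'$. In particular, the zeros in the core are mapped onto $\cE'$.
\item[(b)] Suppose that the matrices of the $j$-blocks are bounded by $C$ in the frame $|\cdot|_*$. If $r$ is the first site of the $r'$-th $j$-block of $W_n$, then $|\Psi_E(r)|_*\asymp|\Psi_{E'}(r')|$.
\end{itemize}
\end{lemma}

\begin{proof}
The pair $(U,V)=(M_j,M_jM_{j-1})$ lies on one of the arcs of Proposition~\ref{p.cov} for the frequency $G^j\alpha$ and the level $n-j$. Follow this arc to its endpoint with $\tr U^{-1}V=2$. There \eqref{e.cubic} reads $(\tr U-\tr V)^2=\lambda^2$. Up to the sign change $(U,V)\mapsto(-U,-V)$, the endpoint is therefore $\rho_{E'}$ for a unique $E'\in\cE'$. Part (b) follows from Proposition~\ref{p.cov} and from \eqref{e.floquet}, applied to the cyclic shifts of the period.

For (a) we attach a label to each point of $S$ with $|\tr U^{-1}V|<2$. Conjugate in $GL(2,\R)$ so that $U^{-1}V$ is a rotation through an angle in $(0,\pi)$. Lift it to the translation by that angle, and lift $U$ in any way. The periodic word is a product of $q'$ factors $U$ and some factors $U^{-1}V$. Its rotation number is thus well defined modulo $q'\pi$, and this is the label. The label is continuous and is not affected by the sign change. On $\Gamma$ it lies in $\frac\pi2+\pi\Z$, so it is constant on the interior of each arc. Hence zeros with the same image $E'$ have the same label.

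Along $\mathrm{int}\,B$ all choices can be made continuously in $E$, so the label is $\pm\pi q_n\cN_n(E)$ plus a constant. Thus $q'$ consecutive zeros have distinct labels, and hence distinct images. The last claim of (a) follows from Lemma~\ref{l.rot}(b).
\end{proof}

\begin{prop}\label{p.mult}
Let $k$ be good and $n\ge k+3$, and let primes refer to the frequency $G^k\alpha$. Then
\begin{itemize}
\item[(a)] $C^{-q_k}Z'_{n-k}(v^{(k)})\le Z_n(v)\le CZ_k(v)\,Z'_{n-k}(v^{(k)})$ for all $v\in\Omega_\alpha$;
\item[(b)] $\bar Z_n\asymp\bar Z_k\,\bar Z'_{n-k}$;
\item[(c)] $Y_n(r)+Y_n(r+d)\ge C^{-q_k^2}Z_n(r)$ for all $r$ and $1\le d\le q_{k-1}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) By Lemma~\ref{l.farey}, each $E\in\cE_n$ is interior to a band $B$ of $x_{j-1}$ with $j\in\{k,k+1\}$. By Lemmas~\ref{l.frame} and \ref{l.match}(b), the squared norm of $\psi_E$ on the $r'$-th $j$-block is comparable to $\tau_k|\Psi_{E'}(r')|^2$. Write $T'$ for the function $T_{n-j}$ of $G^j\alpha$. Summing over $r'$ and using Lemma~\ref{l.band}(a), we obtain
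\begin{equation}\label{e.product}
T_n(E)\asymp T_k(E_B)\,T'(E'),\qquad\sum_{r\in\text{block }r'}g_E(r)\asymp g_{E'}(r')+g_{E'}(r'-1).
\end{equation}
The $j$-block containing $r=r_n(v)$ is a copy of $\Lambda_j(v)\supset\Lambda_k(v)$, and its index is $r'=r_{n-j}(v^{(j)})$. By Lemma~\ref{l.band}(b) and \eqref{e.product}, the term of $E$ in $Z_n(v)$ is at most $C$ times the product of the term of $E_B$ in $Z_k(v)$ and the term of $E'$ in $Z_{n-j}(v^{(j)})$. The last sum is formed with the frequency $G^j\alpha$. The map $E\mapsto E'$ has bounded multiplicity on $B$, by Lemmas~\ref{l.band}(c) and \ref{l.match}(a). Hence
$$
Z_n(v)\le CZ_k(v)\big(Z_{n-k}(v^{(k)})+Z_{n-k-1}(v^{(k+1)})\big).
$$
The second term in the bracket is at most $C$ times the first. To see this, apply Lemma~\ref{l.match} to the frequency $G^k\alpha$ with $j=1$ and $B=[-2,2]$. The blocks now have length at most $4$ and the standard frame can be used, so each term of the second sum is comparable to a separate term of the first. This proves the upper bound.

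For the lower bound take $j=k$, and note that $T_k\le C^{q_k}$ and that $|\Psi_E|$ varies by at most a factor $C^{q_k}$ on a $k$-block. By \eqref{e.product} and Lemma~\ref{l.match}(a), the zeros in the core of any one band of $x_{k-1}$ already contribute at least $C^{-q_k}Z'_{n-k}(v^{(k)})$ to $Z_n(v)$.

(b) The upper bound follows from (a) and \eqref{e.indep}. By \eqref{e.product} and Lemma~\ref{l.match}(a),
$$
\sum_{E\in\cE_n}T_n(E)^{-s}\ge c\sum_{B\text{ band of }x_{k-1}}|B|^s\ \sum_{E'}T'(E')^{-s}.
$$
Each zero of $x_k$ lies in a band of $x_{k-1}$ or $x_{k-2}$, and each such band contains boundedly many of them. Each band of $x_{k-2}$ contains a zero of $x_{k-1}$. By Lemma~\ref{l.band}(a), the first sum on the right is therefore at least $c\sum_{\cE_k}T_k^{-s}$. Since $q_n\asymp q_kq'_{n-k}$, the lower bound follows.

(c) We have $\psi_E(r+d)=R_1(E)\psi_E(r)-R_2(E)\psi_E(r-1)$, where $|R_1|\le C^d$ and $R_2$ is a monic polynomial of degree $d-1$ with real zeros. Some band of $x_{k-1}$ has no zero of $R_2$ in its interior. Its core is at distance at least $C^{-q_k}$ from its endpoints, so $|R_2|\ge C^{-q_k^2}$ on the core. There $|\psi_E(r)|^2+|\psi_E(r+d)|^2\ge C^{-q_k^2}|\Psi_E(r)|^2$. By the proof of (a), this core contributes at least $C^{-q_k}Z_n(r)$ to $Z_n(r)$.
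\end{proof}

\section{The Partition Functions Determine Transport}\label{s.transport}

In this section $\alpha$ is a frequency that has a dense sequence of good levels. In particular, $q_{n+1}=q_n^{1+o(1)}$. All estimates are uniform in $v\in\Omega_\alpha$.

\begin{lemma}\label{l.range}
Let $k\ge2$, $t\ge1$ and $0<\tau\le t$. Let $f$ be smooth and supported in $\{\tau_k\ge\tau\}\cap[-3,\lambda+3]$, with $|f^{(i)}|\le C_it^i$ for all $i$. Then, for every $N\ge1$ and $l\ne m$,
$$
|\langle\delta_l,f(H)\delta_m\rangle|\le C_N'\,t\left(\frac{q_kt}{\tau|l-m|}\right)^N.
$$
\end{lemma}

\begin{proof}
Let $z=E+i\eta$ with $E\in\operatorname{supp}f$ and $0<|\eta|\le1/t$. Let $u=(H-z)^{-1}\delta_m$ and $F(l)=\sum_{i\ge l}|u(i)|^2$. For $l>m$, Green's formula gives $|\eta|F(l)=|\mathrm{Im}\,u(l)\overline{u(l-1)}|$.

Suppose that a $k$-block starts at $l$. Appending a letter to a word $w$ of length at least two multiplies $\tau(w)$ by at most $C$. So $W_k$ has a prefix $w$, occupying an interval $\Lambda$ that starts at $l$, with $|\eta|\tau(w)\asymp\min(1,|\eta|\tau_k)$. Let $u_E$ be the solution at energy $E$ that agrees with $u$ at $l-1$ and $l$. Its real and imaginary parts have Wronskian $\pm\eta F(l)$. Together with \eqref{e.volterra}, this gives
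$$
2\tau(w)|\eta|F(l)\le\|u_E\|_\Lambda^2\le C\|u\|_\Lambda^2.
$$
Thus $F$ decreases by a factor $1-c|\eta|\tau$ across each block. Since $F\le\eta^{-2}$ and the resolvent kernel is symmetric,
$$
|\langle\delta_l,(H-z)^{-1}\delta_m\rangle|\le C|\eta|^{-1}e^{-c|\eta|\tau|l-m|/q_k}.
$$
Insert this into the Helffer--Sj\"ostrand formula \cite{Da}, using an almost analytic extension $\tilde f$ supported in $|\eta|\le1/t$ with $|\bar\partial\tilde f|=O(t(t|\eta|)^N)$.
\end{proof}

At some energies in $\Sigma$, solutions can grow exponentially in the partial quotients. The next lemma avoids these energies.

\begin{lemma}\label{l.energy}
Let $k$ be good. The core of each band of $x_k$ contains an $E\in\Sigma$ such that all solutions of $Hu=Eu$ satisfy
$$
\|u\|_{[-q_n,q_n]}\le(2q_n/q_k)^C\|u\|_{\Lambda_k(v)}\qquad\text{for all }n\ge k.
$$
\end{lemma}

\begin{proof}
Call $j\ge k$ large if $a_{j+1}>\max(4,32C_0)$. By Lemma~\ref{l.rot}(b), $\cN$ maps the core onto an interval of length at least $1/(8q_k)$. Any closed interval of length $1/(8q_j)$ contains one of length $1/(32q_j)$ on which $\mathrm{dist}(q_jy,\Z)\ge1/32$. For large $j$, this length is at least $1/(8q_{j+1})$. Nested intervals give a point $E\in\Sigma$ of the core with $\mathrm{dist}(q_j\cN(E),\Z)\ge1/32$ for all large $j$. By Lemma~\ref{l.rot}(a), $q_j\cN_j(E)$ is not an integer for these $j$, so $|x_j(E)|<2$.

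Hence $d_j\le Ca_{j+1}$ for all $j\ge k$, and the product in Lemma~\ref{l.growth} is at most $(2q_n/q_k)^C$. The interval $[-q_n,q_n]$ meets at most three $n$-blocks. So the transfer matrix from $\Lambda_k(v)$ to any $k$-block meeting it has norm at most $(2q_n/q_k)^C$ in the frame of Lemma~\ref{l.frame}. That lemma finishes the proof.
\end{proof}

Let $\Theta_L$ be the projection onto the sites $|m|>L$. We write $O(t^{-\infty})$ for quantities that decay faster than every power of $t$.

\begin{prop}\label{p.tails}
Fix $\delta\in(0,\frac13)$. For all large $t$ and all good $k$ with $q_k\le t$,
\begin{align}
\|\Theta_{q_kt^\delta}e^{-itH}\delta_0\|^2&\le C\sum_{T_k(E)\le Ct}g_E(r_k(v))+O(t^{-\infty}),\label{e.upper}\\
\|\Theta_{q_k}e^{-itH}\delta_0\|^2&\ge t^{-C\delta}\sum_{t^{1-2\delta}\le T_k(E)\le t^{1-\delta}}g_E(r_k(v))-O(t^{-\infty}),\label{e.lower}
\end{align}
where the sums run over $E\in\cE_k$.
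\end{prop}

\begin{proof}
Since $1/\tau_k$ is $2$-Lipschitz, there is a smooth function $0\le\chi\le1$ with $\chi^{(i)}=O(t^i)$ that is supported in $\{\tau_k\ge t\}\cap[-3,\lambda+3]$ and equals $1$ on $\Sigma\cap\{\tau_k\ge2t\}$. By Lemma~\ref{l.range}, $\|\Theta_{q_kt^\delta}\chi(H)e^{-itH}\delta_0\|=O(t^{-\infty})$. The rest of the wave packet has squared norm at most $\mu_v\{\tau_k\le2t\}$. Covering $\Sigma$ by the bands of $x_{k-1}$ and $x_k$ and using Lemma~\ref{l.band}, we get \eqref{e.upper}.

For \eqref{e.lower}, consider a band $B$ of $x_k$ such that $T=T_k(E_B)$ lies in the indicated range, and write $g=g_{E_B}(r_k(v))$. Take $E\in B$ from Lemma~\ref{l.energy}. By Lemma~\ref{l.band}(a), there is a smooth function $0\le\chi_B\le1$ with $\chi_B^{(i)}=O(T^i)$ that is supported in $\mathrm{int}\,B$ and equals $1$ near $E$. Put $f(x)=\chi_B(x)e^{-itx}$ and $\phi=f(H)\delta_0$. By Lemma~\ref{l.band}, $\|\phi\|^2\le Cg$, and there is a solution $u$ at energy $E$ with $\|u\|_{\Lambda_k(v)}=1$ and $|u(0)|^2\asymp g$.

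Let $\dot u$ be the energy derivative of $u$ with $u(0),u(-1)$ held fixed. Lemma~\ref{l.energy} bounds the value of $\tau$ for the interval $[-q_n,q_n]$ by $(2q_n/q_k)^CT$. So \eqref{e.volterra} gives $\|\dot u\|_{[-q_n,q_n]}\le(2q_n/q_k)^CT$. Consequently $u$ and $\dot u$ grow polynomially, with $|\dot u(m)|\le t|m|^C$ for large $|m|$. Also, for each fixed $\eta>0$ and large $t$,
\begin{equation}\label{e.udot}
\|\dot u\|_{[-q_kt^\eta,\,q_kt^\eta]}\le t^{C\eta}\,t^{1-\delta}.
\end{equation}

The group $e^{iyH}$ acts on polynomially weighted spaces with norms that grow polynomially in $y$. Since $(H-E)\dot u=u$, we have $e^{iyH}\dot u=e^{iyE}(\dot u+iyu)$. Fourier inversion gives $f(H)\dot u=f(E)\dot u+f'(E)u$. At the origin this reads
\begin{equation}\label{e.pairing}
\sum_m\phi(m)\dot u(m)=-ite^{-itE}u(0).
\end{equation}

Choose $\eta\in(0,\delta)$ so that the right side of \eqref{e.udot} is at most $t^{1-\delta/2}$, and let $L=q_kt^\eta$. Split the sum in \eqref{e.pairing} at $|m|=L$ and $|m|=q_kt^{3\delta}$. The outermost part is $O(t^{-\infty})$ by Lemma~\ref{l.range} with $\tau=cT\ge ct^{1-2\delta}$. Using \eqref{e.udot} for the other two parts, we get
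$$
ct\sqrt g\le Ct^{1-\delta/2}\sqrt g+t^{1+C\delta}\|\Theta_L\phi\|+O(t^{-\infty}).
$$
The first term on the right can be absorbed on the left. Lemma~\ref{l.range}, applied to $\chi_B$ with $T$ in place of $t$, shows that $\|\Theta_L\chi_B(H)(1-\Theta_{q_k})\|=O(t^{-\infty})$. Therefore
$$
g\le t^{C\delta}\|\chi_B(H)\Theta_{q_k}e^{-itH}\delta_0\|^2+O(t^{-\infty}).
$$
There are at most $t$ bands, and $\sum_B\chi_B^2\le1$. Summing over $B$ gives \eqref{e.lower}.
\end{proof}

\begin{prop}\label{p.exponent}
Let $m$ be a probability measure on $\Omega_\alpha$. Suppose that along a dense sequence of levels, $\log\int Y_n\,dm/\log q_n\to\Pi(s)$ for all $s>0$, where $\Pi(s)/s$ is bounded and at most $-1$. Then $\int\cM_p(t)\,dm=t^{s+o(1)}$ for every $p>0$, where $\Pi(s)=-p$.
\end{prop}

\begin{proof}
Let $\hat g_E=\int g_E(r_n(v))\,dm$ for $E\in\cE_n$. With $n$ running over the members of the dense sequence with $q_n\le t$, put
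\begin{equation}\label{e.sums}
\mathcal S^+=1+\sum_nq_n^p\sum_{T_n(E)\le Ct}\hat g_E,\qquad
\mathcal S^-=\max_n\ q_n^p\sum_{t^{1-2\delta}\le T_n(E)\le t^{1-\delta}}\hat g_E.
\end{equation}
By the ballistic bound, the sites beyond $t^{1+\delta}$ contribute $O(1)$ to $\cM_p(t)$. For large $t$, the successor $n'$ of each such $n$ in the sequence has $q_{n'}\le q_nt^\delta$. So Proposition~\ref{p.tails} yields, for large $t$,
\begin{equation}\label{e.sandwich}
t^{-C\delta}\mathcal S^--1\le\int\cM_p(t)\,dm\le t^{3p\delta}\mathcal S^+.
\end{equation}
The inner sum in $\mathcal S^+$ is at most $(Ct)^s\int Y_n\,dm=(Ct)^sq_n^{-p+o(1)}$. Hence $\mathcal S^+\le t^{s+o(1)}$.

The function $\Pi$ is convex. Suppose that it is differentiable at $s$, and let $\kappa=-\Pi'(s)\ge1$. Apply Chebyshev's inequality with the parameters $s\pm\eta$, for small $\eta$. It shows that the terms with $|\log T_n/\log q_n-\kappa|>\delta/4$ contribute a vanishing fraction of $\sum\hat g_ET_n(E)^{-s}$. Choose $n$ in the dense sequence with $q_n^\kappa=t^{1-3\delta/2+o(1)}$. All remaining terms then occur in $\mathcal S^-$, so $\mathcal S^-\ge t^{s(1-2\delta)-o(1)}$.

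Letting $\delta\to0$ proves the claim for all but countably many $p$. It extends to all $p$, since $\cM_p$ is monotone in $p$ and $s$ is continuous in $p$.
\end{proof}

\section{Large Partial Quotients Produce Slow Sites}\label{s.slow}

Fix $s>0$. The strict inequality $P(s)<\bar P(s)$ rests on the following statement.

\begin{prop}\label{p.slow}
For every $\varepsilon>0$ there is a string $a_1,\dots,a_n$ with $n\ge7$, whose first three and last four entries equal $3$, such that $Z_n(r)\le\varepsilon\bar Z_n$ at the site $r=1$.
\end{prop}

\begin{proof}
We take $n=m+5$ with $m=2l+3$. The free entries are $a_4,\dots,a_{m+1}$. We will send $a_{m+1}$ to infinity, then $a_m$, and so on down to $a_4$, and finally choose $l$ large.

\emph{Step 1: coordinates.} Where $|x_j|<2$, there is a unique way to write $\pm M_j=\cos\varphi_j+\sin\varphi_j\,O_j$ with $\varphi_j\in(0,\pi)$ and $O_j$ conjugate to $\sJ$ in $SL(2,\R)$. Suppose that $|x_j|,|x_{j+1}|<2$. Let $A=\pm M_j$ and $A'=\pm M_{j+1}$ with these signs, and put $\varphi=\varphi_j$, $\vartheta=\varphi_{j+1}$. The traces of $A,A',AA'$ are
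$$
x=2\cos\varphi,\qquad y=2\cos\vartheta,\qquad z=2\cos\varphi\cos\vartheta-2\gamma\sin\varphi\sin\vartheta,
$$
where $\gamma=-\frac12\tr(O_jO_{j+1})>0$. By \eqref{e.cubic},
$$
\gamma=\gamma(\varphi,\vartheta)=\Big(1+\frac{\lambda^2}{4\sin^2\varphi\,\sin^2\vartheta}\Big)^{1/2}.
$$

The commutators $\mathcal C_j=M_{j+1}^{-1}M_j^{-1}M_{j+1}M_j$ satisfy $\mathcal C_j=\mathcal C_{j-1}^{-1}$. So a single unimodular basis, continuous in $E$ and independent of $\alpha$, diagonalizes all of them. Write $\mathcal C_j=\mathrm{diag}(\bar\eta/\eta,\eta/\bar\eta)$, where $\eta+\bar\eta=1$ and $\eta\bar\eta=\varkappa:=(4+\lambda^2)^{-1}$. The positive numbers $\eta,\bar\eta$ are exchanged when $j$ increases by one. The matrices $A\mathcal C_j^{-1}$, $A'\mathcal C_j$, $AA'\mathcal C_j$ are conjugate to $A$, $A'$, $AA'$. Comparing traces shows that the diagonals of $A$, $A'$, $AA'$ are $(\bar\eta x,\eta x)$, $(\eta y,\bar\eta y)$, $(\eta z,\bar\eta z)$. Hence
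\begin{equation}\label{e.entries}
\begin{aligned}
A_{12}A_{21}&=\varkappa x^2-1,&\qquad A'_{12}A'_{21}&=\varkappa y^2-1,\\
A_{12}A'_{21}&=\eta z-\varkappa xy,&A_{21}A'_{12}&=\bar\eta z-\varkappa xy.
\end{aligned}
\end{equation}
These formulas for the entries hold for all $E$ and any choice of signs.

On $\sigma_j$ define $\zeta_j=\frac12\log|A_{12}/A_{21}|$. Then $e^{|\zeta_j|}\le C\|M_j^\circ\|$. Changing variables from $E$ to $x_j$ and using \eqref{e.floquet} and \eqref{e.weights}, we get
\begin{equation}\label{e.mass}
\int_{\sigma_j}e^{|\zeta_j|}\,dE\le C.
\end{equation}
By \eqref{e.entries}, $e^{\zeta_{j+1}-\zeta_j}$ and its reciprocal are the moduli of the two expressions in the second line, divided by $\sqrt{(1-\varkappa x^2)(1-\varkappa y^2)}$. Therefore
$$
\zeta_{j+1}-\zeta_j=(-1)^j\ell(\varphi_j,\varphi_{j+1}),
$$
where $\ell$ is a bounded, continuous, symmetric function on $(0,\pi)^2$ that depends only on $\lambda$. Those two expressions never vanish, and both are negative at $\varphi=\vartheta=\pi/2$. Adding them gives
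\begin{equation}\label{e.cosh}
\cosh\ell=\frac{\gamma\sin\varphi\sin\vartheta-(1-4\varkappa)\cos\varphi\cos\vartheta}{\sqrt{(1-4\varkappa\cos^2\varphi)(1-4\varkappa\cos^2\vartheta)}}.
\end{equation}

\emph{Step 2: an operator inequality.} Let $K_0$ and $K_\pm$ be the operators on $L^2(0,\pi)$ with the bounded, positive, symmetric kernels $\pi^{-1}\gamma^{-s}$ and $\pi^{-1}\gamma^{-1-s}e^{\pm\ell}$. We claim that the spectral radius $\varrho$ of $K_+K_-$ satisfies
\begin{equation}\label{e.gap}
\varrho<\|K_0\|^2.
\end{equation}
By Jentzsch's theorem, $\varrho$ is an eigenvalue with a positive normalized eigenfunction $F$. With $K_c=\frac12(K_++K_-)$, we have
$$
\varrho=\langle K_+F,K_-F\rangle=\|K_cF\|^2-\tfrac14\|(K_+-K_-)F\|^2\le\|K_c\|^2.
$$
By \eqref{e.cosh}, $K_c$ commutes with the reflection $\varphi\mapsto\pi-\varphi$, so its positive normalized eigenfunction $F_c$ is even. The function $\gamma$ is even in each variable separately. Hence the second term in the numerator of \eqref{e.cosh} does not contribute to $\langle F_c,K_cF_c\rangle$. Put $h(\varphi)=\sin\varphi/\sqrt{1-4\varkappa\cos^2\varphi}$. Since $4\varkappa<1$, we have $h<1$ almost everywhere, and so
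$$
\|K_c\|=\langle F_c,K_cF_c\rangle=\langle hF_c,K_0hF_c\rangle<\|K_0\|.
$$

\emph{Step 3: one large partial quotient.} For bounded measurable $F\ge0$ on $(0,\pi)$, set
$$
I_j^\pm(F)=\int_{\sigma_j}e^{\pm(-1)^j\zeta_j}F(\varphi_j)|\varphi_j'|^{-s}dE,\qquad
I_j^0(F)=\frac1{q_j}\int_{\sigma_j}F(\varphi_j)|\varphi_j'|^{1-s}dE.
$$
Fix $j\ge3$ and $a_1,\dots,a_j$, and let $b=a_{j+1}\to\infty$. We claim that
\begin{equation}\label{e.step}
\limsup b^sI^\pm_{j+1}(F)\le I_j^\mp(K_\mp F),\qquad\liminf b^sI^0_{j+1}(F)\ge I_j^0(K_0F).
\end{equation}
Let $\Delta$ be a finite union of compact intervals in $\{|x_j|<2\}$. On $\Delta$ we have $x_{j+1}=\tr(M_j^bM_{j-1})=\pm D\cos(b\varphi_j+\theta)$, where $D,\theta$ are smooth and independent of $b$. By \eqref{e.cubic}, $D^2=4+\lambda^2/\sin^2\varphi_j$. Thus the bands of $x_{j+1}$ in $\Delta$ have spacing $(1+o(1))\pi/(b|\varphi_j'|)$. On each of them $\varphi_{j+1}$ runs through $(0,\pi)$, and
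$$
|\varphi'_{j+1}|=(1+o(1))\,b\,|\varphi_j'|\,\gamma(\varphi_j,\varphi_{j+1})
$$
uniformly. Take $\varphi_{j+1}$ as the variable of integration on each band. The sum over the bands is a Riemann sum, and $q_{j+1}\sim bq_j$. This proves \eqref{e.step}, with equalities, when all integrals are restricted to $\Delta$. The second inequality follows by enlarging $\Delta$.

For the first we must control the complement of $\Delta$. If $|x_j(E)|\ge2$, then $\|M_j^i\|\to\infty$ as $|i|\to\infty$, because $M_j\ne\pm I$. The form $Q_{W_j}$ is positive definite, and
$$
\det\sum_{0\le i<N}M_j^i(M_j^i)^T=\frac12\sum_{0\le i,i'<N}\|M_j^{i-i'}\|_{HS}^2.
$$
So $\tau(W_j^N)/N\to\infty$ at such an $E$. Now fix $L$. By continuity, compactness and the superadditivity of $\tau$, we can choose $\Delta$ so that for all large $b$,
\begin{equation}\label{e.edges}
\tau_{j+1}\ge\tau(W_j^b)\ge Lb\qquad\text{on }[-2,2+\lambda]\setminus\Delta.
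\end{equation}
By \eqref{e.floquet} and \eqref{e.mass}, this set contributes at most $C\|F\|_\infty L^{-s}$ to $b^sI_{j+1}^\pm(F)$. Letting $L\to\infty$ proves \eqref{e.step}.

\emph{Step 4: the last large partial quotient.} Let $F_0$ be the indicator function of $[\pi/3,2\pi/3]$. We claim that, as $b=a_{m+1}\to\infty$,
\begin{equation}\label{e.last}
\limsup b^sZ_n(1)\le C\big(I_m^+(1)+I_m^-(1)\big),\qquad\liminf b^s\bar Z_n\ge c\,I_m^0(F_0).
\end{equation}
Choose $\Delta$ as in \eqref{e.edges} with $j=m$, large enough to contain the cores. The zeros outside $\Delta$ contribute at most $2L^{-s}$ to $b^sZ_n(1)$. By Lemma~\ref{l.rot}(a), the zeros of $x_n$ in $\Delta$ have asymptotic density $q_n|\varphi_m'|/(\pi q_m)\asymp b|\varphi_m'|$.

In the frame in which $M_m$ is a rotation, averaging over its powers and using \eqref{e.floquet} gives $Q_w=b|\varphi_m'|(I+o(1))$ on $\Delta$, for both $(m+1)$-blocks $w$. Hence $T_n\ge b|\varphi_m'|$ at these zeros, for large $b$. On the cores, $\|M_{m+1}\|\le D\le C$ in this frame. As $W_n$ consists of boundedly many $(m+1)$-blocks, \eqref{e.deriv} gives $T_n\le Cb|\varphi'_m|$ there. This proves the second inequality.

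For the first, recall that all traces up to level $n$ are bounded at a zero of $x_n$. Rescale the basis of Step~1 so that the off-diagonal entries of $M_m$ have equal modulus. By \eqref{e.entries}, $M_m$ and $M_{m+1}$ are then bounded, and so is $M_n$. Undoing the rescaling gives $|\Psi_E(1)|^2\asymp\|M_n\|\le Ce^{|\zeta_m|}$. Each zero in $\Delta$ thus contributes at most $Ce^{|\zeta_m|}(b|\varphi_m'|)^{-1-s}$ to $Z_n(1)$. This proves \eqref{e.last}.

\emph{Step 5.} Apply \eqref{e.last}, and then \eqref{e.step} for $j=m-1,\dots,3$. The iterated upper limit of $Z_n(1)/\bar Z_n$ is at most
$$
C\,\frac{\|(K_+K_-)^l1\|_\infty+\|(K_-K_+)^l1\|_\infty}{\langle F_0,K_0^{2l}F_0\rangle}.
$$
Here we used \eqref{e.mass}, together with $|\varphi_3'|\ge1$ on $\sigma_3$ and $|\varphi_3'|\le C$ on its cores. The kernels are bounded, so the numerator is at most $(\varrho+o(1))^l$. The denominator is at least $c\|K_0\|^{2l}$, because the top eigenfunction of $K_0$ is positive. By \eqref{e.gap}, the quotient tends to zero as $l\to\infty$.
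\end{proof}

Slow sites are rare, but a typical phase meets them at a positive fraction of all scales. We exploit this by a fractional moment estimate of the kind used for disordered systems; compare \cite{GLT}. Say that a string $\mathbf a$ of length $n_0$ \emph{occurs at $k$} if $(a_{k+1},\dots,a_{k+n_0})=\mathbf a$ and both $k$ and $k+n_0$ are good.

\begin{prop}\label{p.frac}
There are a string $\mathbf a$ as in Proposition~\ref{p.slow}, of length $n_0$, and a constant $c_1>0$ with the following property. If $\mathbf a$ occurs at $k_1,\dots,k_h$, and successive members of the list $k_1,\dots,k_h,n$ increase by at least $n_0+6$, then
$$
\Big(\int Z_n(v)^{1/2}\,dm_\alpha\Big)^2\le Ce^{-c_1h}\bar Z_n.
$$
\end{prop}

\begin{proof}
Take the string given by Proposition~\ref{p.slow} for an $\varepsilon$ to be chosen, and let $q_*$ be the denominator of the continued fraction $[\mathbf a]$. Let $D_i$ be the event $r_{n_0}(v^{(k_i)})=1$, and let $X$ be the number of these events that occur.

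Given $\mathcal I\subset\{1,\dots,h\}$, cut at the levels $k_i$ and $k_i+n_0$ for $i\in\mathcal I$ only. Proposition~\ref{p.mult}(a) bounds $Z_n(v)$ by the product of the partition functions of the pieces. Integrate with \eqref{e.indep}, and reassemble the averages with Proposition~\ref{p.mult}(b). Each cut costs a factor $C$. On each piece $\mathbf a$, the restriction to $D_i$ gains a factor $\varepsilon/q_*$. Hence
$$
\int Z_n\prod_{i\in\mathcal I}\one_{D_i}\,dm_\alpha\le C\,(C\varepsilon/q_*)^{\#\mathcal I}\,\bar Z_n,
$$
where $C$ does not depend on the string. Summing over $\mathcal I$ gives $\int Z_n2^X\,dm_\alpha\le C(1+C\varepsilon/q_*)^h\bar Z_n$.

The events $D_{i'}$ with $i'>i$ are determined by $v^{(k_i+n_0)}$. Given this sequence, $D_i$ has probability at least $1/(4q_*)$, since it holds whenever the origin lies in the first $k_i$-block of $\Lambda_{k_i+n_0}(v)$. So $\int2^{-X}dm_\alpha\le(1-1/(8q_*))^h$. Choose $\varepsilon$ with $C\varepsilon\le1/16$ and apply the Cauchy--Schwarz inequality. This gives the claim with $c_1=1/(16q_*)$.
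\end{proof}

\section{Proof of the Main Theorems}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.pressure}]
For $\nu$-almost every $\alpha$, the ergodic theorem shows that $n^{-1}\log q_n$ tends to a finite positive constant, and that every finite string appears among the partial quotients with a positive frequency.

\emph{Step 1: existence of the limits.} We use a two-sided version of the block renormalization, in the spirit of \cite{AF}. Let $\hat\nu$ be the natural extension of $\nu$ to sequences $(a_j)_{j\in\Z}$, and put $\theta=[a_0,a_{-1},\ldots]$. Equip the fiber $\Omega_\alpha$ with the probability measure proportional to $(1+\theta v_0)\,dm_\alpha$. The two $1$-blocks have total weights $a_1+\theta$ and $a_1+\theta+1$, whose ratio is $1+[a_1,a_0,\ldots]$. Hence the map $\mathcal R$ that shifts $(a_j)$ and sends $v$ to $v^{(1)}$ preserves the resulting measure.

Let $\mathcal R_0$ be the first return map to $\{a_{-3}=\dots=a_3=3\}$, with return times $k_1<k_2<\cdots$. Fix $s$. The functions $F_i=\log(CZ_{k_i}(v))$ are bounded above. By Proposition~\ref{p.mult}(a),
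$$
F_{i+i'}\le F_i+F_{i'}\circ\mathcal R_0^i\qquad(i,i'\ge6).
$$
Kingman's theorem for $\mathcal R_0^6$ and $\mathcal R_0^7$ shows that $F_i/i$ converges almost surely in $[-\infty,0]$ along the multiples of $6$ and along the multiples of $7$. The two limits agree, so the limit is $\mathcal R_0$-invariant.

The limit is also invariant under the shift of $v$. Indeed, almost surely the sites $0$ and $1$ lie in the same $n$-block for all large $n$, and $Z_n(r+1)\asymp Z_n(r)$. By the ergodicity of $m_\alpha$, the limit depends only on $(a_j)$. By the ergodicity of $\hat\nu$, it is constant.

For a general $\alpha$, apply this result at its first good level and use both bounds in Proposition~\ref{p.mult}(a). We obtain good levels $n_i$, depending only on $\alpha$ and asymptotic to a multiple of $i$, along which $\log Z_n(v)/\log q_n$ tends almost surely to a constant $P(s)$. Proposition~\ref{p.mult}(b) gives $\bar P(s)$ in the same way.

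\emph{Step 2: the lower bound.} Let $0\le j<n$. If $E\in\cE_n$ and $|x_j(E)|>2$, then $\cN_n(E)$ is within $C_0/q_{j+1}$ of $q_j^{-1}\Z$, by Lemma~\ref{l.rot}(a). The values of $\cN_n$ on $\cE_n$ are equally spaced, so the proportion of such zeros is at most $C/a_{j+1}$. The mean of $\log d_j$ over $\cE_n$ is therefore at most $C+\log a_{j+1}$. By \eqref{e.deriv} and Lemma~\ref{l.growth} with $k=0$, we have $T_n\le Cq_n\prod_{j<n}(Cd_j)^6$. So the mean of $\log T_n$ is at most $C\log q_n$. Jensen's inequality and \eqref{e.weights} now give
$$
-\int\log Z_n\,dm_\alpha\le s\int\sum_{E\in\cE_n}g_E(r_n(v))\log T_n(E)\,dm_\alpha\le Cs\log q_n,
$$
with $C$ independent of $s$. By Fatou's lemma, $P(s)\ge-Cs$. Jensen's inequality also gives $\bar P(s)\ge-Cs$. Both functions are thus finite and convex. By monotonicity in $s$, convergence for rational $s$ implies convergence for all $s$.

\emph{Step 3: the upper bound.} Let $E\in\cE_n$, and let $\iota_j$ be the minimum of $\tau(w)/|w|$ over the two $j$-blocks. By superadditivity, $\iota_j$ is nondecreasing and $\iota_2\ge1/3$. We claim that $\iota_{k+2}\ge(1+c)\iota_k$ for good $k<n$.

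Each $(k+2)$-block consists of boundedly many $k$-blocks, among which the pairs $\mathtt{00}$, $\mathtt{01}$ and $\mathtt{10}$ occur. Equality in Minkowski's inequality would make the transported forms of all these blocks proportional. The matrices of the two $k$-blocks would then preserve a common positive definite form, and so they would commute, which is false. By Lemma~\ref{l.frame}, these matrices and the forms divided by $\tau_k$ range over a compact set. This proves the claim.

Good levels have positive density and $\log q_n=O(n)$. So $T_n\ge2\tau_n\ge q_n^{1+c}$ for large $n$, with $c=c(\lambda,\nu)>0$. Hence $\bar P(s)\le-(1+c)s$.

\emph{Step 4: the strict inequality.} Fix $s$. For almost every $\alpha$ and large $n$, Proposition~\ref{p.frac} applies with $h\ge c_2\log q_n$, for some $c_2>0$. By Markov's inequality, $Z_n(v)\le q_n^{-c_1c_2/2}\bar Z_n$ with probability tending to one. Thus $P(s)<\bar P(s)$.

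\emph{Step 5: from $Z_n$ to $Y_n$.} For large $n$ there is a good level $k$ with $n^{1/4}\le q_{k-1}\le q_k\le n^{1/3}$. Call a residue $r$ bad if $Y_n(r)<e^{-n^{3/4}}Z_n(r)$. If $r$ and $r+d$ are both bad and $1\le d\le q_{k-1}$, then Proposition~\ref{p.mult}(c) gives $C^{-q_k^2}\le e^{-n^{3/4}}(1+C^d)$. This is false for large $n$. So $r_n(v)$ is bad with probability at most $2n^{-1/4}$.

Pass to the subsequence $(n_{i^5})$, which is still dense and makes these probabilities summable. By the Borel--Cantelli lemma, $\log Y_n(v)/\log q_n\to P(s)$ along it for almost every $v$ and all rational $s$. Monotonicity gives the same for all $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main2}]
The continuity of $\beta,\bar\beta$ and the inequalities between them follow from Theorem~\ref{t.pressure}. Fix a frequency $\alpha$ and a dense sequence as in that theorem.

(a) Apply Proposition~\ref{p.exponent} to the point mass at a typical $v$. A power law $t^{s+o(1)}$ is preserved by time averaging.

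(b) Since $\int Y_n\,dm_\alpha\asymp\bar Z_n$, the first claim is Proposition~\ref{p.exponent} with $m=m_\alpha$. In this case $\hat g_E\asymp1/q_n$ in \eqref{e.sums}.

For the second claim, let $X_t(E)=1/\cN([E-\frac1t,E+\frac1t])$ for $E\in\Sigma$, and let $k$ be good. If $\tau_k(E)\ge Ct$, then $E$ lies in a band of $\cB_k$ of length at most $1/t$, so $X_t(E)\le Cq_k$ by Lemma~\ref{l.rot}(b). Since $\tau_k\ge q_k/3$, this shows in particular that $X_t\le t^{1+o(1)}$. On a band of $x_k$ with $T_k(E_B)\le t^{1-\delta}$, Lemma~\ref{l.band}(c) gives $X_t\ge cq_k$. All bands of $\cB_k$ have $\cN$-measure comparable to $1/q_k$. So the distribution of $CX_t$ under $\cN$ satisfies \eqref{e.upper} and \eqref{e.lower} with weights comparable to $1/q_k$. Its moments therefore satisfy \eqref{e.sandwich}, and the proof of Proposition~\ref{p.exponent} applies.

(c) Let $\mathcal U\subset\Omega_\alpha$ be a nonempty cylinder set. For large good $n$, let $R_n$ be the set of residues around which the periodic word $W_n$ shows the pattern defining $\mathcal U$. Every $(n+1)$-block begins with $W_n^3$. By minimality, the gaps of $R_n$ are thus bounded independently of $n$. For $r\in R_n$, consider the event that the origin is at position $r$ in the second $n$-block of $\Lambda_{n+1}(v)$. It is contained in $\mathcal U$ and has probability at least $1/(8q_n)$. Proposition~\ref{p.mult}(c), with a fixed large $k$, now gives
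$$
\int_{\mathcal U}Y_n\,dm_\alpha\ge\frac1{8q_n}\sum_{r\in R_n}Y_n(r)\ge c_{\mathcal U}\bar Z_n.
$$
By Proposition~\ref{p.exponent}, $\int_{\mathcal U}\cM_p(t)\,dm_\alpha=t^{p\bar\beta(p)+o(1)}$.

The moment $\cM_p(t)$ is continuous in $v$. So for all $\varepsilon>0$ and $t_0$, the set of $v$ with $\cM_p(t)>t^{p\bar\beta(p)-\varepsilon}$ for some $t>t_0$ is open and dense. By (a), the same is true of the condition $\cM_p(t)<t^{p\beta(p)+\varepsilon}$. Both statements hold equally for the time averages. Intersect these sets over rational $p,\varepsilon,t_0$, and use monotonicity in $p$. The coding $\omega\mapsto v$ is a homeomorphism after countable sets are removed, so we obtain a residual set of phases.

(d) Compare the sums \eqref{e.sums} for the point mass at an arbitrary $v$ with those for $m_\alpha$. Only terms with $q_n\le t$ and $T_n\le Ct$ occur. For these, \eqref{e.weights} gives $ct^{-2}/q_n\le g_E(r_n(v))\le t/q_n$. By \eqref{e.sandwich} and the bounds that follow it,
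$$
t^{p\bar\beta(p)-2-o(1)}\le\cM_p(t)\le t^{p\bar\beta(p)+1+o(1)}
$$
for all $p$ outside a countable set. Now let $p\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The Gauss measure $d\alpha/((1+\alpha)\log2)$ is ergodic and equivalent to Lebesgue measure, and $\log a_1$ is integrable with respect to it. Apply Theorem~\ref{t.main2}.
\end{proof}

\section{Some Open Problems}\label{s.open}

The proof of Proposition~\ref{p.slow} needs arbitrarily large partial quotients, so our strict inequality says nothing about frequencies of bounded type. We expect it to persist there.

\begin{conj}
For the Fibonacci frequency and all $\lambda,p>0$, the exponent $\beta^+(p)$ at almost every phase is strictly smaller than the growth exponent of the phase-averaged moment.
\end{conj}

Theorem~\ref{t.main} shows that $\tilde\alpha_l^\pm$ is almost surely constant, but it does not describe the exceptional phases, because the gap between $\beta(p)$ and $\bar\beta(p)$ may close as $p\to0$. Similarly, part (c) proves the phase dependence at order $p$ through the upper exponents.

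\begin{question}
For a typical frequency, which values do $\tilde\alpha_l^\pm$ and $\tilde\beta^\pm(p)$ take as $\omega$ varies? What are the Hausdorff dimensions of their level sets?
\end{question}

Since $P$ and $\bar P$ come from a subadditive theorem, we know little about them beyond convexity.

\begin{question}
Are $\beta$ and $\bar\beta$ real analytic in $p$ and $\lambda$? How does $\bar\beta(p)-\beta(p)$ behave as $\lambda\to0$?
\end{question}

Finally, our theorems give invariance under the Gauss map only outside a null set of frequencies, which may depend on $\lambda$.

\begin{question}
Are the upper and lower growth exponents of $\int\cM_p(t)\,d\omega$ the same for $\alpha$ and $G\alpha$, for every irrational $\alpha$?
\end{question}

\begin{thebibliography}{DGLQ}

\bibitem[AH]{AH} S.~Abe, H.~Hiramoto, Fractal dynamics of electron wave packets in one-dimensional quasiperiodic systems, \textit{Phys. Rev. A} \textbf{36} (1987), 5349--5352.

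\bibitem[AF]{AF} P.~Arnoux, A.~Fisher, The scenery flow for geometric structures on the torus: the linear setting, \textit{Chinese Ann. Math. Ser. B} \textbf{22} (2001), 427--470.

\bibitem[BS]{BS} J.-M.~Barbaroux, H.~Schulz-Baldes, Anomalous quantum transport in presence of self-similar spectra, \textit{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} \textbf{71} (1999), 539--559.

\bibitem[BIST]{BIST} J.~Bellissard, B.~Iochum, E.~Scoppola, D.~Testard, Spectral properties of one-dimensional quasi-crystals, \textit{Comm. Math. Phys.} \textbf{125} (1989), 527--543.

\bibitem[Bo]{Bo} B.~Bowditch, Markoff triples and quasifuchsian groups, \textit{Proc. London Math. Soc.} \textbf{77} (1998), 697--736.

\bibitem[CQ]{CQ} J.~Cao, Y.~Qu, Almost sure dimensional properties for the spectrum and the density of states of Sturmian Hamiltonians, \textit{Adv. Math.} \textbf{478} (2025), 110387.

\bibitem[DG]{DG} D.~Damanik, A.~Gorodetski, Almost sure frequency independence of the dimension of the spectrum of Sturmian Hamiltonians, \textit{Comm. Math. Phys.} \textbf{337} (2015), 1241--1253.

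\bibitem[DGLQ]{DGLQ} D.~Damanik, A.~Gorodetski, Q.-H.~Liu, Y.-H.~Qu, Transport exponents of Sturmian Hamiltonians, \textit{J. Funct. Anal.} \textbf{269} (2015), 1404--1440.

\bibitem[DGY]{DGY} D.~Damanik, A.~Gorodetski, W.~Yessen, The Fibonacci Hamiltonian, \textit{Invent. Math.} \textbf{206} (2016), 629--692.

\bibitem[DKL]{DKL} D.~Damanik, R.~Killip, D.~Lenz, Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity, \textit{Comm. Math. Phys.} \textbf{212} (2000), 191--204.

\bibitem[DL]{DL} D.~Damanik, D.~Lenz, Uniform spectral properties of one-dimensional quasicrystals, I. Absence of eigenvalues, \textit{Comm. Math. Phys.} \textbf{207} (1999), 687--696.

\bibitem[DT]{DT07} D.~Damanik, S.~Tcheremchantsev, Upper bounds in quantum dynamics, \textit{J. Amer. Math. Soc.} \textbf{20} (2007), 799--827.

\bibitem[Da]{Da} E.~B.~Davies, \textit{Spectral Theory and Differential Operators}, Cambridge University Press, 1995.

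\bibitem[GLT]{GLT} G.~Giacomin, H.~Lacoin, F.~Toninelli, Marginal relevance of disorder for pinning models, \textit{Comm. Pure Appl. Math.} \textbf{63} (2010), 233--265.

\bibitem[G1]{G86} W.~Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, \textit{Invent. Math.} \textbf{85} (1986), 263--302.

\bibitem[G2]{G03} W.~Goldman, The modular group action on real $SL(2)$-characters of a one-holed torus, \textit{Geom. Topol.} \textbf{7} (2003), 443--486.

\bibitem[GS]{GS} I.~Guarneri, H.~Schulz-Baldes, Upper bounds for quantum dynamics governed by Jacobi matrices with self-similar spectra, \textit{Rev. Math. Phys.} \textbf{11} (1999), 1249--1268.

\bibitem[IRT]{IRT} B.~Iochum, L.~Raymond, D.~Testard, Resistance of one-dimensional quasicrystals, \textit{Physica A} \textbf{187} (1992), 353--368.

\bibitem[JL]{JL} S.~Jitomirskaya, Y.~Last, Power-law subordinacy and singular spectra, I. Half-line operators, \textit{Acta Math.} \textbf{183} (1999), 171--189.

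\bibitem[KKL]{KKL} R.~Killip, A.~Kiselev, Y.~Last, Dynamical upper bounds on wavepacket spreading, \textit{Amer. J. Math.} \textbf{125} (2003), 1165--1198.

\bibitem[LQW]{LQW} Q.-H.~Liu, Y.-H.~Qu, Z.-Y.~Wen, The fractal dimensions of the spectrum of Sturm Hamiltonian, \textit{Adv. Math.} \textbf{257} (2014), 285--336.

\bibitem[M]{M} G.~Mantica, Quantum intermittency in almost-periodic lattice systems derived from their spectral properties, \textit{Physica D} \textbf{103} (1997), 576--589.

\bibitem[P]{P} F.~Pi\'echon, Anomalous diffusion properties of wave packets on quasiperiodic chains, \textit{Phys. Rev. Lett.} \textbf{76} (1996), 4372--4375.

\end{thebibliography}

\end{document}
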